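\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\La}{\Lambda}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\Aug}{\mathrm{Aug}}
\newcommand{\cU}{\mathsf U}
\newcommand{\cN}{\mathsf N}
\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}

\title{The Classification of Lagrangian Fillings for 2-Bridge Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

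\begin{abstract}
We classify the exact Lagrangian fillings, orientable or not, of Legendrian $2$-bridge links in Legendrian rational form. Up to Hamiltonian isotopy they are the pinching sequence fillings of Capovilla-Searle, Hughes and Weng, as those authors conjectured. Fillings therefore correspond bijectively to cluster seeds of the ungraded augmentation variety, and they are counted by a product of Catalan numbers. The case of a single block is Casals' conjecture in type $A$. The proof slices an arbitrary filling by holomorphic disks and uses inflation to show that it factors through a saddle cobordism.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this article, we determine all exact Lagrangian fillings of an infinite family of Legendrian links, most of which have only non-orientable fillings. Much is known about how to build fillings and tell them apart. Ekholm, Honda and K\'alm\'an \cite{EHK} and Pan \cite{Pan} found a Catalan number of distinct fillings of the max-tb $(2,n)$ torus link, and Casals and Gao \cite{CG} found links with infinitely many. Casals \cite[Conjecture 5.1]{Cas} proposed that the fillings of $ADE$ links are classified by cluster seeds. Capovilla-Searle, Hughes and Weng \cite{CHW} carried this picture into the non-orientable setting. For $2$-bridge links they put a cluster structure on the ungraded augmentation variety, realized every seed by a filling, and conjectured that there are no other fillings.

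These results are lower bounds. An upper bound requires a Hamiltonian isotopy starting from a filling about which nothing is known. Eliashberg and Polterovich \cite{EP} proved that the max-tb unknot has one filling, and Thomson \cite{Tho} proved that the Hopf link has two orientable fillings. To our knowledge, the literature contains no other nonempty classification, and none that involves a non-orientable surface or a surface of negative Euler characteristic.

\subsection{Main results}
Let $\La[n_1,\dots,n_k]$ be the link in Legendrian rational form of \cite{CHW}, where $n_1,n_k\geq1$ and $n_i\geq2$ for $1<i<k$. Its front is recalled in Section~\ref{sub:links}. We exclude the degenerate sequences $[1,2,\dots,2,1]$, including $[1,1]$, which give the two-component unlink. Since $\La[n]$ is Legendrian isotopic to $\La[n+1,1]$, we may assume $k\geq2$. Write $C_n=\frac1{n+1}\binom{2n}n$.

\begin{thm}\label{thm:main}
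The link $\La[n_1,\dots,n_k]$ has exactly
\[
C_{n_1-1}C_{n_2-2}\cdots C_{n_{k-1}-2}C_{n_k-1}
\]
exact Lagrangian fillings up to compactly supported Hamiltonian isotopy. Each is Hamiltonian isotopic to a filling constructed by an admissible pinching sequence in the sense of \cite{CHW}.
\end{thm}

We assume nothing about the orientability, topology or Maslov class of the fillings. Theorem~\ref{thm:main} proves the conjecture stated after \cite[Theorem 1.2]{CHW}. For example, the left-handed trefoil $\La[2,2]$ has exactly one filling, a M\"obius band, and the torus link $\La[n]$ has exactly $C_n$. Together with \cite[Theorems 1.1 and 1.2]{CHW}, we obtain the following.

\begin{cor}\label{cor:seeds}
Every exact Lagrangian filling of $\La[n_1,\dots,n_k]$ is Hamiltonian isotopic to a decomposable one and induces a cluster chart of $\Aug_u(\La[n_1,\dots,n_k])$. This gives a bijection between Hamiltonian isotopy classes of fillings and cluster seeds. All of the fillings are smoothly isotopic.
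\end{cor}

Our main tool applies to any Legendrian link $\La$ with a filling $L$. Consider a sphere $T\subset S^3$ whose characteristic foliation runs from pole to pole. We say that $T$ has \emph{two rungs} if it meets $\La$ in four points, lying in pairs on two leaves of that foliation. We fill $T$ by holomorphic disks and stretch the neck along $L$. The rungs force the disks to cut $L$ along two canonical arcs, and one of these defines a class $\ell_T\in H^1(L;\Z)$. On the other hand, a symplectic surface $D$ disjoint from $L$ has a linking class $\ell(D)\in H^1(L;\Z)$.

\begin{thm}[Proposition~\ref{prop:criterion}]\label{thm:criterion}
Let $T$ have two rungs. Let $D$ be a symplectic surface disjoint from $L$, conical at infinity over a transverse link that meets $T$ at most in its poles. If $\ell(D)=-\ell_T$, then $L$ factors up to Hamiltonian isotopy through one of two saddle cobordisms determined by $T$.
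\end{thm}

Every interior crossing of a twist region is enclosed by a sphere with two rungs, so it remains to find $D$. Sometimes the sphere at an adjacent crossing supplies it. When this never happens, we pass a strand around $S^3$ to create a sphere with three rungs, and we find $D$ using the disks that fill it. This last step is what handles the non-orientable part of $L$.

The ingredients have earlier sources. Eliashberg \cite{El} decomposed symplectic fillings by filling spheres with disks, and Christian and Menke \cite{CM} extended this to tori. We stretch the neck along a Lagrangian and straighten broken curves as Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} and Thomson \cite{Tho} do for flat surfaces. Inflation is due to Lalonde and McDuff \cite{LM}. Adaloglou and Hauber \cite{AH} have recently combined straightened disks with inflation in their work on monotone tori in $\C P^2$.

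\subsection{Further questions}
Sections~\ref{sec:slice} and~\ref{sec:pinch} do not use the $2$-bridge hypothesis, which suggests the following.

\begin{question}
Does every nontrivial non-split alternating link have a max-tb representative all of whose fillings satisfy the hypothesis of Theorem~\ref{thm:criterion} for some sphere?
\end{question}

\begin{question}
What is the fundamental group of the space of fillings of $\La[n_1,\dots,n_k]$ in a given Hamiltonian isotopy class?
\end{question}

\section{Background on Legendrian Links}\label{sec:background}

In this section we fix a model of the pinch move, introduce the spheres that we will fill by disks, and bound the Euler characteristic of a filling of a $2$-bridge link.

\subsection{Exact Lagrangian fillings and pinch moves}\label{sub:pinch}
Let $\omega=d\lambda$ be the standard form on $\C^2$, with $\lambda$ radial, so that $\C^2\setminus0$ is the symplectization of $(S^3,\xi)$. A \emph{filling} of $\La\subset S^3$ is a properly embedded Lagrangian surface $L$ that equals the cone over $\La$ outside a compact set and on which $\lambda$ has a compactly supported primitive. It has no closed components \cite{Gr}. Let $\Fill(\La)$ be the set of fillings up to compactly supported Hamiltonian isotopy. Exact cobordisms induce maps between these sets, and Legendrian isotopies induce bijections.

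The symplectization of $\R^3$, used in \cite{CHW}, is the complement of a ray in $\C^2$. A ray can be removed by a symplectomorphism that is the identity outside any given neighborhood of it \cite{Str}, so both settings give the same set $\Fill(\La)$.

\begin{defn}
A \emph{site} for $\La$ is a contact embedding of a region
\[
U=\{|x|\leq\eta,\ |y|\leq10w/\eta,\ |z|\leq w+\delta\}\subset(\R^3,\ker(dz-y\,dx)),
\]
where $\eta,w,\delta>0$, that meets $\La$ in the two strands $\{y=0,\ z=\pm w\}$.
\end{defn}

On the cone over $U$, write $\lambda=\rho(dz-y\,dx)$, $Y=\rho y$ and $s=\log\rho$. Then $\omega=d\rho\wedge dz+dx\wedge dY$. For a function $g(x,s)\leq1$, let $L_g$ be the two-sheeted graph
\[
(Y,z)=\pm(\partial_xF,\partial_\rho F),\qquad F=w\rho\,g^{3/2},
\]
over $\{g\geq0\}$. If $0$ is a regular value of $g$ and $\partial_sg\geq0$, then $L_g$ is a smooth exact Lagrangian. It is embedded because $\partial_\rho F>0$ where $g>0$. It lies in the cone over $U$ if $|\partial_xg|\leq5/\eta$ and $\partial_sg$ is small, and it is conical where $\partial_sg=0$.

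Choose a bump function $\theta(x)$ supported in $|x|<\eta/2$, with maximum $\theta(0)=2$, with $|\theta'|\leq5/\eta$, and with $1$ as a regular value. Choose a function $\nu(s)$ that decreases slowly from $1$ to $0$, with $\nu'<0$ where $0<\nu<1$. Then $g=1-\theta\nu$ defines the usual saddle cobordism. In its negative end the two strands are replaced by two cusps facing each other.

We say that $L$ is \emph{pinchable at $U$} if it is Hamiltonian isotopic to the concatenation of some filling with this saddle. This property is unchanged by an isotopy through sites, since such an isotopy extends to a contact isotopy preserving $\La$. Saddles at disjoint sites commute up to Hamiltonian isotopy.

\subsection{Round spheres}

\begin{defn}
A sphere $T$ bounding a chosen ball in $S^3$ is \emph{round} if its characteristic foliation has exactly two singular points, both nondegenerate of index $1$, and every other leaf joins them. These points are the \emph{poles}. The \emph{north} pole is the one where the co-orientation of $\xi$ points out of the ball. The nonsingular leaves are \emph{meridians}, and a circle in $T$ transverse to the meridians is a \emph{parallel}.

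We say that $T$ has \emph{$r$ rungs} if it meets $\La$ transversely in $2r$ points lying in pairs on $r$ distinct meridians. Each pair consists of a \emph{north point} and a \emph{south point}, and the segment between them is a \emph{rung}. A \emph{two-point sphere} is a round sphere meeting $\La$ transversely in two points on distinct meridians.

A \emph{sector} is a closed lune bounded by the meridians through two points of $\La$. It is \emph{free} if it contains no other point of $\La$.
\end{defn}

\begin{lem}\label{lem:sector}
A free sector determines a site up to isotopy, and this class is constant in families of round spheres with a free sector. The site can be chosen disjoint from any given transverse link that meets $T$ only in its poles.
\end{lem}

\begin{proof}
Foliate a neighborhood of $T=T_0$ by round spheres $T_x$. If the given link passes through a pole, arrange that the nearby poles lie on it. Label the meridians by $z\in S^1$, using a smooth family of parallels. Away from the poles we then have $\xi=\ker(dz-y\,dx)$ for a unique function $y$. By the contact condition $y$ is strictly monotone along each meridian, and it tends to $\pm\infty$ at the poles. So the neighborhood, with its two arcs of poles removed, is $I_x\times\R_y\times S^1_z$.

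After an $x$-dependent change of $z$, the two strands at the sides of the sector are $\{y=0,\ z=\pm w\}$. For small $\eta$ and $\delta$ the region $U$ is a site. All choices vary in connected families.
\end{proof}

\begin{exmp}[Vertical spheres]\label{ex:vertical}
The complement of the circle $\{z_2=0\}$ in $S^3$ has coordinates $(x,y,z)\in(-1,1)\times\R\times S^1$ with $x=\operatorname{Re}z_1$ and $\xi=\ker(dz-y\,dx)$. We may therefore draw fronts on a cylinder. The level set $\{x=c\}$ is a round sphere bounding $\{x\leq c\}$. Its meridians are the $y$-lines, and north is the direction of decreasing $y$. A crossing of the front at $x=c$ gives a rung, whose north point is on the descending strand.

Near $y=-\infty$ the contact form is proportional to $dx+r^2dz$, where $r^2=-1/y$, and the missing circle is $\{r=0\}$. We can push a Legendrian arc across this circle by pushing its projection to the $(r,z)$-plane across the origin. This Legendrian isotopy is the \emph{binding move}; compare \cite{GL}. It replaces a short, steeply descending piece of a front by a right cusp, a strand running left and upward around the cylinder, and a left cusp.
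\end{exmp}

\begin{exmp}[Boxes]\label{ex:box}
A twist region is modeled on the two \emph{rails} $z=\pm\varepsilon\sin\pi x$ in $\R^3$, where $\varepsilon$ is as small as we like. Let $e_j$ be the crossing at $x=j$. Let $u_j$ and $v_j$ be the upper and lower edges of the front over $[j,j+1]$.

For $i<j$, a \emph{box} $T_{ij}$ is the boundary of a smooth convex body with the following properties. It is symmetric under each of $x\mapsto i+j-x$, $y\mapsto-y$ and $z\mapsto-z$. It has two flat faces, in $x=i$ and $x=j$, through which the rails pass, and it is positively curved elsewhere.

At a singular point the tangent plane contains $\partial_y$, so $y=0$ and the plane is horizontal. The singular points are thus the highest and lowest points, and both are nondegenerate of index $1$. Tightness excludes closed leaves, so $T_{ij}$ is round. The equator $\{z=0\}$ is transverse to $\xi$ off the flat faces and is a limit of parallels. Hence $T_{ij}$ has two rungs, at $e_i$ and $e_j$, and its two sectors are crossed, up to homotopy away from the poles, by the halves $y\leq0$ and $y\geq0$ of the equator.

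The north points are the left end of $u_i$ and the right end of $u_{j-1}$. The south points are the left end of $v_i$ and the right end of $v_{j-1}$.
\end{exmp}

If the faces of a box are moved off the crossings, its four points lie on four distinct meridians. Two of the free sectors then lie between a left point and a right point. We call these the \emph{long} sectors.

\begin{lem}\label{lem:merge}
Consider such a box enclosing exactly two crossings. Pinching at one of its long sectors gives a tangle that is Legendrian isotopic, near the box, to a single crossing.
\end{lem}

\begin{proof}
Write $\C^2=\R^2_\bq\times\R^2_\bp$. Near the Legendrian unknot $\{\bp=0\}\subset S^3$, standard coordinates are $x=\arg\bq$, $y=2\bq^\perp\cdot\bp/|\bq|^2$ and $z=\bq\cdot\bp/|\bq|^2$. In them, a level set of $\operatorname{Re}z_1$ near its minimum is
\[
z^2+y^2/4=c^{-2}\cos^2x-1,
\]
which is convex and symmetric. Up to rescaling, we can deform the box to this sphere through symmetric convex spheres, keeping the long sectors free.

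We may therefore compute in the front of Example~\ref{ex:vertical}. There the core of the twist region, pushed off $\{z_2=0\}$, is a single left cusp. Number the strands from the bottom, and let $\sigma_i$ be a crossing of strands $i$ and $i+1$. Write $\cU$ for two cusps joining $(12)(34)$ and $\cN$ for nested cusps joining $(14)(23)$. Reidemeister II moves give
\begin{equation}\label{eq:R2}
\cU=\cN\sigma_1\sigma_2,\qquad \cN=\cU\sigma_2\sigma_1
\end{equation}
at the left end of a front, and the reversed identities at the right end.

The two-copy of a left cusp is $\cU\sigma_2$, so our tangle is $\cU\sigma_2\sigma_1^2=\cN\sigma_1$. The sector between strands $2$ and $3$ is long. Pinching there and applying a Reidemeister I move gives $\cN=\cU\sigma_2\sigma_1$, the twist region with one crossing.
\end{proof}

We fix this sector and this isotopy, and call the resulting local cobordism a \emph{merge} of the two crossings. It plays the role of the $D_4^-$ cobordism of \cite{CZ}. Merges of disjoint pairs of crossings commute.

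\subsection{Legendrian 2-bridge links}\label{sub:links}
The link $\La[n_1,\dots,n_k]$ has front $\cU\sigma_2^{n_1}\sigma_1^{n_2}\sigma_2^{n_3}\cdots$, closed on the right by $\cU$ if $k$ is odd and by $\cN$ if $k$ is even. It is convenient to make all blocks look alike. For $m=(m_1,\dots,m_k)$ with $m_i\geq0$, let
\[
\La(m)=\cN\sigma_1\cdot\sigma_2^{m_1+2}\sigma_1^{m_2+2}\sigma_2^{m_3+2}\cdots,
\]
closed by $\sigma_1\cN$ if $k$ is odd and by $\sigma_2\cU$ if $k$ is even. By \eqref{eq:R2}, we have $\La(m,0)\simeq\La(m)$ and, for $k\geq2$,
\begin{equation}\label{eq:dictionary}
\La(m)\simeq\La[m_1+1,m_2+2,\dots,m_{k-1}+2,m_k+1].
\end{equation}
The $k$ twist regions are the \emph{blocks}. A crossing of a block is \emph{interior} if it is neither the first nor the last, so there are $|m|=\sum m_i$ interior crossings. Again by \eqref{eq:R2}, $\La(m)$ is the standard two-component unlink if $|m|=0$ and the max-tb unknot if $|m|=1$.

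We use the ungraded Seidel isomorphism of Ekholm and Dimitroglou Rizell \cite{Ek,DR}, as stated in \cite[Theorem 4.1]{CST}. For any filling $L$ of a Legendrian knot, orientable or not, $\dim H_*(L;\Z_2)$ equals the dimension of the contact homology linearized at the induced augmentation.

\begin{lem}\label{lem:euler}
Every filling $L$ of $\La(m)$ satisfies $\chi(L)\geq2-|m|$.
\end{lem}

\begin{proof}
Assume $k\geq2$. If $\La(m)$ has two components, then they cross in one of the first two blocks. Attaching a merge cobordism there gives a filling of a knot, raises $|m|$ by one and lowers $\chi$ by one. So we may assume that $\La(m)$ is a knot.

Use the front \eqref{eq:dictionary}. Its dg-algebra has $|m|+2k$ Reeb chords, and we claim that every linearized differential has rank at least $k$. Let $c_i$ be the first crossing of block $i+1$, for $1\leq i<k$. By \cite[Proposition 3.15 and the proof of Lemma 3.16]{CHW}, $\partial c_i$ is a polynomial in the crossings of the first $i$ blocks. Its derivative with respect to the last crossing of block $i$ is a product of continuants, none of which vanishes at an augmentation. So the linearizations of the $\partial c_i$ are independent.

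Put base points $t_1,t_2$ at the right cusps. The chord at the first cusp has differential $t_1+F$, where $F$ is a polynomial in the crossings. The base points cut the knot into two arcs, and rescaling chords according to their endpoints on one arc moves an augmentation in a family with $dt_1\neq0$. The tangent vector of this family is killed by each $d(\partial c_i)$ but not by $dF$. This proves the claim.

Hence $b_0(L)+b_1(L)\leq|m|$. Since $b_0(L)\geq1$, the lemma follows.
\end{proof}

\section{Slicing a Filling by Holomorphic Disks}\label{sec:slice}

In this section $L$ is a filling of an arbitrary Legendrian link $\La$. We first set up the neck-stretching and describe how a disk with boundary on a round sphere can break. We then treat spheres with two rungs and with three rungs.

\subsection{Divisors}
A \emph{divisor} is a properly embedded symplectic surface $D\subset\C^2\setminus L$ that is conical at infinity over a positively transverse link $\partial D\subset S^3\setminus\La$. Its \emph{linking class} $\ell(D)\in H^1(L;\Z)$ sends a loop in $L$ to its linking number with $D$. We fix the overall sign in \eqref{eq:class} below.

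\begin{rmk}\label{rmk:collar}
A family of positively transverse curves $K_s$ sweeps out a symplectic surface in $(\R\times S^3,d(e^s\alpha))$ if $\alpha(\dot K_s)+d\alpha(\partial_sK_s,\dot K_s)>0$. Slowing the family down preserves this inequality, and any family satisfies it if it is slow enough.

Consider a symplectic disk in a large star-shaped ball that misses $L$ and meets the boundary transversely in a positively transverse knot. It follows that the disk extends to a divisor with the same linking class, and that we can change its boundary by any transverse isotopy in $S^3\setminus\La$. If the isotopy avoids $\partial D$, it creates no new intersections with $D$.
\end{rmk}

\subsection{Stretching the neck}
Give $L$ a complete metric of nonpositive curvature, whose ends are isometric to the end of $\R^2$ and whose closed geodesics are nondegenerate. On a disk component take the flat metric. On any other component take a hyperbolic metric with funnels, and replace each warping function by a convex one that eventually has slope $1$. Each homotopy class of paths then contains a unique geodesic, which is nondegenerate of index zero. No nonconstant geodesic loop is contractible.

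The cone over a neighborhood of a component of $\La$ is a neighborhood of the zero section in $(T^*(\R^2\setminus0),\bq\cdot d\bp)$. Extend these coordinates from the ends to a Weinstein neighborhood $\{r\leq\epsilon\}$ of $L$, where $r=|\bp|$. Extend $|\bq|$ to a Liouville-homogeneous function $R$ on $\C^2\setminus0$, and let $W=\{R\leq R_0\}$ for a large $R_0$. We place our round spheres in $\partial W$.

We choose the coordinates so that each sphere is a cotangent fiber near each of its points on $\La$. When we use several spheres at once, they are all vertical planes of one front near $\La$, so a single choice serves for all of them. The metric and these coordinates are now fixed.

Let $J_\infty$ be a tame almost complex structure on $W\setminus L$ that preserves $\xi$ along $\partial W$. On $\{r\leq\epsilon\}$ we require it to send a horizontal vector to $r$ times the corresponding vertical vector. It is then cylindrical over the unit cotangent bundle. Define $J_n$ on $W$ by replacing the factor $r$ with $\varrho_n(r)=\varrho(nr)/n$, where $\varrho>0$ is constant near $0$ and $\varrho(r)=r$ for $r\geq1$. This is a neck-stretching sequence. On the ends,
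\[
d(|\bq|^2/2)\circ J_n=-\varrho_n^{-1}\,\bq\cdot d\bp .
\]
So $J_n$ also preserves $\xi$, and $\partial W$ is strictly $J_n$-convex for every $n$.

We call $(R_0,\epsilon,J_\infty)$ the \emph{auxiliary data}. Any two choices are joined by a path. We can choose the data to make any given divisor holomorphic.

The following is the theorem on filling by disks of Bedford--Gaveau, Gromov and Eliashberg \cite{BG,Gr,El}. See \cite{GS} for smooth tame structures.

\begin{thm}
Let $J$ be a tame almost complex structure on $W$ with strictly $J$-convex boundary. A sphere $T\subset\partial W$ with exactly two complex points, both elliptic, bounds a unique $3$-ball $M$ foliated, away from these points, by embedded $J$-holomorphic disks. Their boundaries foliate the rest of $T$ and are transverse to its characteristic foliation.
\end{thm}

We call these disks the \emph{leaves} of $T$. Leaves of disjoint spheres have unlinked boundaries, so they are disjoint by positivity of intersections. Disjoint spheres therefore bound disjoint balls.

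Co-orient $M$ by the outward co-orientation of $T$. Suppose that a leaf $Q$ misses $L$, and let $M_Q$ be the union of the leaves north of $Q$. Since $\partial M_Q$ consists of $Q$ and a cap in $\partial W$, we have
\begin{equation}\label{eq:class}
\ell(Q)(u)=u\cdot M_Q\qquad\text{for all }u\in H_1(L),
\end{equation}
up to a universal sign, which we normalize to be $+$. Also, $M_Q\cap L$ is generically a compact $1$-manifold. This gives the \emph{parity rule}: a leaf disjoint from $L$ has an even number of points of $\La$ north of it.

\subsection{Limits of leaves}
The area of a leaf is at most $\int_T|\omega|$. We can therefore apply the SFT compactness theorem for curves with boundary \cite[Section 11.3]{BEHWZ}, \cite{Abb}: leaves for $J_n$ with $n\to\infty$ subconverge to a holomorphic building. It has a top level in $W\setminus L$, middle levels in the symplectization of the unit cotangent bundle, and a bottom level in $T^*L$.

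In the neck, the boundary condition is a cylinder over Legendrian fibers. Outside the neck it is only totally real, but there one needs only Gromov compactness and the area bound. Convexity keeps the leaves over a compact part of $L$. The small leaves around the poles do not depend on $n$, and they keep the other leaves away from the poles.

\begin{lem}\label{lem:limits}
The boundary of a limit of leaves reaches at most one point of $\La$ on each meridian. Suppose that it reaches at most two points of $\La$ in total. Then one of the following holds.
\begin{enumerate}
\item The limit is a single disk in $W\setminus L$.
\item The boundary reaches exactly two points. The top level consists of two half-disks with one negative puncture each, asymptotic to a geodesic $\gamma$ between these points and to its reverse. They are joined through trivial strips to one strip with two positive punctures.
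\end{enumerate}
The same holds if the auxiliary data and the sphere vary in convergent sequences.
\end{lem}

\begin{proof}
The domain degenerates along disjoint circles and arcs. An innermost circle would bound a sphere or a plane. There are no holomorphic spheres. There are no planes in the top level because $L$ is exact, and none in the other levels because no closed geodesic is contractible. So there are only arcs.

By the Hopf lemma, the boundary of a nonconstant top-level component is positively transverse to the meridians. The boundary of each leaf crosses every meridian once. It follows that there are no disk bubbles on $T$, and that the limit boundary never runs along a meridian. It therefore enters the neck at most once on each meridian, which proves the first assertion.

Suppose that an arc had both ends on a part of the boundary converging to the same point of $\La$. It would cut off a disk lying in $T^*L$ with boundary on one fiber, and its chord would be a contractible geodesic loop. So every arc joins parts of the boundary that converge to different points of $\La$. If there is no arc, we are in case (1).

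Otherwise the arcs are parallel, and the building is a chain of strips with a top-level half-disk at each end. All of its chords lie in one homotopy class up to reversal, so they lie over one geodesic. Each strip has a positive puncture, so exactly one strip has two. The others have equal action at their two ends and are trivial.
\end{proof}

\subsection{Spheres with two rungs}
From now on, $M\cap L$ means the intersection after a small perturbation of $M$ that makes it transverse.

\begin{prop}\label{prop:two}
Let $T$ have two rungs, with north points $p$ and $p'$. There are embedded arcs $\gamma_T,\gamma'_T\subset L$, joining the north points and the south points respectively, that are independent of the auxiliary data up to isotopy and have the following properties for large $n$.
\begin{enumerate}
\item $M\cap L$ consists of $\gamma_T$, $\gamma_T'$ and null-homotopic circles. This persists, with the ends of the arcs sliding along, if $T$ is moved slightly along $\La$.
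\item The leaf $Q$ through the midpoint of a rung misses $L$ and separates the north points from the south points. Its linking class is the class $\ell_T$ dual to the co-oriented arc $\gamma_T$.
\item Let $D$ be a divisor whose boundary meets $T$ at most in the poles. There is an embedded symplectic disk $P$, bounded by a parallel through $p$ and $p'$, that meets $L$ cleanly along $\gamma_T$ and meets $D$ positively. It has a nowhere zero normal field that is conormal to $\gamma_T$ along $\gamma_T$ and points north along $\partial P$. The push-offs $P_+$ and $P_-$ along this field have linking classes $0$ and $\ell_T$.
\end{enumerate}
Part (3) also holds for a two-point sphere, with $\ell_T=0$.
\end{prop}

We call $Q$ a \emph{middle leaf}. Exchanging the two sides of $T$ exchanges north and south, so (3) also gives a disk through $\gamma_T'$.

\begin{proof}
Let $F_t$ be the leaf through the point $t$ of the meridian of $p$, where $t=0$ at $p$ and $t>0$ to the north.

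\textbf{Unbroken leaves.} If $t$ stays away from $\La$, a limit of the $F_t$ reaches at most one point of $\La$. By Lemma~\ref{lem:limits} it lies in $W\setminus L$. So these leaves avoid a fixed neighborhood of $L$ for large $n$, uniformly in $t$. By the parity rule, a leaf through the middle of one rung also crosses the other rung. A leaf with $t$ positive and bounded away from $0$ is then north of all four points.

\textbf{Leaves near $p$.} Fix an accuracy. We claim that for each sufficiently small $r_0$ there is $t_0>0$ such that the following holds for $|t|\leq t_0$ and large $n$.
\begin{quote}
$(*)$ The set $F_t\cap\{r\leq2r_0\}$ is a single strip. Over $r_0/2\leq r\leq2r_0$, its two ends are $C^1$-close in the cylindrical metric, to the given accuracy, to the trivial strips over a geodesic $\gamma$ from $p$ to $p'$ and over its reverse.
\end{quote}
Otherwise there is a sequence of counterexamples with $r_0\to0$, $t/r_0\to0$ and $nr_0\to\infty$. These leaves approach $p$ and lie north of a middle leaf. Their limit is therefore as in Lemma~\ref{lem:limits}(2), with the points $p$ and $p'$. The leaves reach a depth $r\ll r_0$, so the strip with two positive punctures forms below the level $r_0$. At that level the leaves converge to two trivial strips, a contradiction.

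The same argument makes $(*)$ uniform over a path of auxiliary data and over small displacements of $T$. Only finitely many geodesics occur, by the area bound. So $\gamma$ is locally constant in $t$ and in these parameters, and hence constant.

The inner strips in $(*)$, for $|t|\leq t_0$, sweep out a contractible subset of $T^*L$ that contains $M_Q\cap L$. So $M_Q\cap L$ consists of an arc homotopic to $\gamma$ and null-homotopic circles. The same applies to the south points. With \eqref{eq:class}, this proves (1) and (2). Since $\gamma$ is homotopic to an embedded arc and the curvature is nonpositive, $\gamma$ is itself embedded.

\textbf{The disk $P$.} Choose the data so that $D$ is holomorphic. Using $(*)$, cut off the two ends of the inner strip of $F_{t_0}$ so that they agree with the trivial strips near $r=r_0$. Then replace the part with $r\leq r_0$ by
\[
T^*\gamma=\{(\gamma,a\dot\gamma):|a|\leq r_0\}.
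\]
For fine enough accuracy, the result is an embedded symplectic disk $P$ with $P\cap L=\gamma$. Its boundary is a parallel, since $\gamma$ is transverse to the convex boundary of $L\cap W$. It is holomorphic near $D$.

\textbf{The normal field.} Along $T^*\gamma$, take the unit conormal of $\gamma$ that points to the north side of $\partial P$ at $p$. The push-off of $T^*\gamma$ and the inner strip of $F_{t_0}$ are rectangles in $T^*L\setminus L$ with nearly the same ends, and both pass north of $p$. The second passes north of $p'$. So does the first, since a fiber circle is not contractible in $T^*L\setminus L$. As $\pi_2(T^*L\setminus L)=0$, the two rectangles are homotopic, with their sides in the punctured fibers.

Extend the field over the two halves of $P\setminus\gamma$ so that it points north along $\partial P$, allowing interior zeros for now. The push-off $P_+$ is homotopic in $(W\setminus L,T\setminus\La)$ to $F_{t_0}$, and then through leaves to the north pole. Thus $\ell(P_+)=0$.

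Push the boundary of this homotopy slightly off $T$ within $\partial W$. It then avoids the boundaries of both halves of $P$, so $P_+$ has intersection number zero with each half. The zeros can therefore be cancelled within each half.

Finally, the region swept out between $P_+$ and $P_-$ meets $L$ in $\gamma$, so $\ell(P_-)=\ell_T$. For a two-point sphere the argument is the same. There $\gamma$ separates the inside from the outside, so $\ell_T=0$.
\end{proof}

\subsection{Spheres with three rungs}
With three rungs we need only one leaf that misses $L$.

\begin{prop}\label{prop:three}
Let $T$ have three rungs. For generic $J_\infty$ and large $n$, some leaf $Q$ misses $L$ and satisfies one of the following: the points of $\La$ north of $Q$ are exactly two north points, or the points of $\La$ south of $Q$ are exactly two south points.
\end{prop}

\begin{proof}
Choose a point $a$ in the interior of one rung, and take a limit of the leaves through $a$. It can reach $\La$ only on the other two rungs, so Lemma~\ref{lem:limits} applies. Suppose that we are in case (2).

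A leaf has Fredholm index $1$. The part of the building below the top level is homotopic to the strip $T^*\gamma$, which also has index $1$. Indeed, for a flat metric its normal operator is surjective, with kernel the conormal translation, and the index is unchanged under deformations without conjugate points. The indices of the two half-disks therefore sum to zero.

The half-disks have injective boundary arcs, so they are somewhere injective outside the neck. For generic $J_\infty$ they are regular. Both then have index zero, and there are only countably many such half-disks. Each meets the rung at most once, so we can choose $a$ on none of them.

The leaf $Q$ through $a$ then misses $L$ for large $n$. It has one point of the first rung north of it. By the parity rule it crosses exactly one of the other two rungs. The third rung lies entirely south or entirely north of it, and these are the two cases of the statement.
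\end{proof}

\section{A Criterion for Pinching}\label{sec:pinch}

In this section we prove Theorem~\ref{thm:criterion}. The idea is to push $L$ to infinity across one half of the disk $P$. This requires a wide neighborhood of that half, which we get by inflating along $P_+$ and $P_-$. Inflating along $D$ at the same time keeps $L$ exact.

If $T$ has two rungs, the meridians of the north points bound two sectors. Either one can be made free by a small perturbation of $T$ near the south points, and then it determines a site.

\begin{prop}\label{prop:criterion}
Let $T$ have two rungs. Let $D$ be a divisor with $\ell(D)=-\ell_T$ whose boundary meets $T$ at most in the poles. Then $L$ is pinchable at one of the two sectors of $T$. If $T$ is a two-point sphere, then $L$ is pinchable at both of its sectors.
\end{prop}

\begin{proof}
For a two-point sphere take $D=\emptyset$. Let $P$ be as in Proposition~\ref{prop:two}(3). The link $\partial D$ meets the northern cap of $\partial P$ at most once, so $D\cdot P\leq1$. By positivity, one of the two halves of $P$ is disjoint from $D$. Call it $H$. If $D=\emptyset$, then $H$ may be either half.

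Make the sector containing $H\cap T$ free, and take the coordinates of Lemma~\ref{lem:sector} on it. By Remark~\ref{rmk:collar}, applied with the two points on $\La$ fixed, we can extend $P$ to a plane that is conical over a parallel $K$ equal to $\{x=y=0\}$ near the sector. It meets $L$ cleanly along a line $\gamma$.

\textbf{A thin neighborhood.} Extend the coordinates $(x,y,z)$ to a standard neighborhood of $K$, framed by $T$. The normal field of Proposition~\ref{prop:two}(3) trivializes the normal bundle of $P$ compatibly with this framing and with $L$. The symplectic neighborhood theorem then gives a tube
\[
P\times\{|x|<\eta,\ |Y|<\eta h\},\qquad \omega=\omega|_P+dx\wedge dY,\qquad L=\gamma\times\{Y=0\}.
\]
Here $h$ is a positive function on $P$. Above some level $\rho_0$ we have $h=\rho$, and the coordinates are those of the cone. If $D$ meets $P$, we perturb $D$ near the intersection point to be a fiber of the tube \cite[Lemma 2.3]{Go}, and we take $h$ constant there.

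Since $\int_\gamma\lambda=0$, the part of $H$ below the level $\rho_0$ has area $2w\rho_0$. Fix a small $\delta$. Choose a function $\kappa(s)$ that increases slowly from $-1$ to $1$, with $\kappa'>0$ where $|\kappa|<1$, and with $\kappa=1$ for $\rho\geq\rho_0$. The curve $\gamma_0=\{z=\pm\partial_\rho(w\rho\kappa^{3/2})\}$ lies in the strip $Z=\{\rho>0,\ |z|\leq w+\delta\}$. Below $\rho_0$ it encloses the same area $2w\rho_0$, and the rest of $Z$ has area $2\delta\rho_0$.

There is thus an area-preserving embedding of $Z$ into a small neighborhood of $H$ in $P$ that takes $\gamma_0$ to $\gamma$ and is the identity above $\rho_0$. We use it to extend the coordinates $(\rho,z)$.

Shrink $\eta$ so that $U$ is a site disjoint from $\partial D$. Let $V$ be the union of the tube over $Z$ and the part of the cone over $U$ above $\rho_0$. Then $V$ is contractible and disjoint from $D$, and $L\cap V$ is the strip $L_\kappa$ of Section~\ref{sub:pinch}.

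\textbf{Inflation.} Choose a function $\psi(x,y)$ that is odd and nondecreasing in $y$ and vanishes near $y=0$ and for $|x|\geq0.9\eta$. For $y\geq0.9\eta$, we require it to be independent of $y$ and to equal $1$ when $|x|\leq\eta/2$. Regard $\psi=\psi(x,Y/h)$ as a function on the tube and on $V$.

The closed form $dx\wedge d\psi$ is supported in the tube, away from $L$, and is dual to $\mu(P_++P_-)$ for some $\mu>0$. Add a form of the same kind, dual to $\mu D$ and supported in a thin product tube around $D$. Call the sum $\tau$. The form $\omega+A\tau$ is symplectic for all $A\geq0$, since in each tube it only enlarges the area form of the normal disk. At infinity, $\tau$ is pulled back from $S^3$.

Choose a primitive $\beta$ of $\tau$ that is also pulled back from $S^3$ at infinity. Up to sign, the class of $\beta|_L$ is
\[
\mu\bigl(\ell(P_+)+\ell(P_-)+\ell(D)\bigr)=0.
\]
Since $L\cup V$ retracts onto $L$, we can change $\beta$ by an exact form so that $\beta=0$ near $L$ and $\beta=-\psi\,dx$ on $V$.

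Fix $A\geq10w\rho_0/\eta$. Extend $\rho$ homogeneously at infinity, and let $\chi(\rho)$ cut off from $1$ to $0$ over a unit interval of $\log\rho$, very far out. There $\omega$ has size $\rho$ in the cylindrical metric, while $d(\chi\beta)$ is bounded. Hence the forms
\[
\omega_t=\omega+tA\,d(\chi\beta),\qquad 0\leq t\leq1,
\]
are all symplectic. By Moser's argument, $(\C^2,\omega_1)$ is symplectomorphic to $(\C^2,\omega)$ by a map that is the identity near $L$ and near infinity.

On $V$ we have
\[
\omega_1=d\rho\wedge dz+dx\wedge d\widetilde Y,\qquad \widetilde Y=Y+A\chi\psi .
\]
For $|x|\leq\eta/2$ and every $\rho>0$, the range of $\widetilde Y$ contains $[-10w\rho/\eta,10w\rho/\eta]$. We have therefore found a symplectic embedding into $(\C^2,\omega)$ of the \emph{entire} cone over $U\cap\{|x|\leq\eta/2\}$. It is the standard embedding for large $\rho$, and it pulls $L$ back to $L_\kappa$.

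\textbf{The isotopy.} In this cone, consider $L_{g_c}$ for
\[
g_c(x,s)=\kappa(s)-\theta(x)\nu(s-c).
\]
We have $\partial_sg_c\geq0$. If $g_c=\partial_sg_c=0$, then $\kappa=\nu=\theta=1$, so $\partial_xg_c\neq0$. Thus the $L_{g_c}$ form a compactly supported exact isotopy of embedded Lagrangians.

For $c\ll0$ we have $L_{g_c}=L_\kappa$. For $c\gg0$, the filling is conical over the pinched link on a long range of levels where the embedding is standard, and above that range it is the saddle cobordism. So $L$ is pinchable at $U$.
\end{proof}

\begin{cor}\label{cor:merge}
Let $e_j$ be an interior crossing of a twist region, and let $T=T_{j-1,j+1}$. Suppose that a divisor $D$ has $\ell(D)=-\ell_T$ and that $\partial D$ meets $T$ at most in the poles. Then $L$ factors through the merge of $e_{j-1},e_j$ or the merge of $e_j,e_{j+1}$.
\end{cor}

\begin{proof}
Moving both faces of $T$ slightly to the left makes one sector between the north points free, and moving both to the right makes the other free. By Proposition~\ref{prop:criterion}, $L$ is therefore pinchable at a long sector of a box enclosing one of these two pairs of crossings.

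Suppose that this is not the sector fixed in Lemma~\ref{lem:merge}. For the pinched link, the box is a two-point sphere. So the pinched filling is pinchable at the other long sector. The two sites are disjoint, and hence $L$ is pinchable there too.
\end{proof}

\section{Fillings of $\La(m)$ Factor through Merges}\label{sec:merge}

In this section we prove the following statement, which is the inductive step of the classification.

\begin{thm}\label{thm:merge}
If $|m|\geq1$, then every filling $L$ of $\La(m)$ factors through a merge in some block with $m_i\geq1$.
\end{thm}

We first attach an arc in $L$ to each interior crossing and reduce to the case where these arcs are disjoint. We then use a sphere with three rungs at the junction of two blocks.

Suppose that a block has crossings $e_1,\dots,e_N$. For $1<j<N$ put $T_j=T_{j-1,j+1}$, and write $\gamma_j$, $\gamma_j'$ and $\ell_j$ for its arcs and class. Choose $T_{j+1}$ much thinner than $T_j$, so that the two meet only along the right face of $T_j$. Let $K_j$ be a parallel of $T_j$ that crosses both flat faces along the line $y=0$. Then $K_j$ meets $T_{j+1}$ exactly in its poles. By Remark~\ref{rmk:collar}, a middle leaf of $T_j$ extends to a divisor with boundary $K_j$ and class $\ell_j$.

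\subsection{The arc of a crossing}

\begin{lem}\label{lem:pieces}
We have $\chi(L)=2-|m|$. The part of $L$ cut off by the arcs of $T_j$ is a disk, whose boundary can be oriented to run from left to right along both rails. The part cut off by the arcs of $T_{j-1,j+2}$ is an annulus with one rail on each boundary circle.
\end{lem}

\begin{proof}
In each block with $N\geq3$, choose a chain of intervals $[i,i+2]\subset\dots\subset[1,N]$, each longer by one than the last. Take the corresponding nested boxes, and move them slightly so that they are disjoint. They bound disjoint balls, so Proposition~\ref{prop:two}(1) gives $2|m|$ disjoint arcs. Cut $L$ along them, and count boundary circles using Example~\ref{ex:box}.

Inside the smallest box of a block, each arc joins the right end of one rail to the left end of the other. This gives one circle, oriented as claimed. Between $T_{ij}$ and $T_{i,j+1}$, the boundary runs in turn through $\gamma_{T_{ij}}$, $v_j$, $\gamma'_{T_{i,j+1}}$, $\gamma'_{T_{ij}}$, $u_j$ and $\gamma_{T_{i,j+1}}$. This is again one circle, and the same holds for an extension to the left. Outside all of the boxes, the arcs join $u_1$ to $u_{N-1}$ and $v_1$ to $v_{N-1}$. This is the pattern of the unlink $\La(0,\dots,0)$, so it gives two circles.

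The cut surface thus has $|m|+2$ boundary circles. By Lemma~\ref{lem:euler}, its Euler characteristic is at least $|m|+2$. So equality holds and every component is a disk. The piece inside $T_{j-1,j+2}$ is a union of two such disks along two arcs. It has two boundary circles, so it is an annulus.
\end{proof}

Let $\alpha_j=\alpha(e_j)$ be the arc, in the disk inside $T_j$, that joins the two points of $\La$ over $e_j$.

\begin{lem}\label{lem:adjacent}
If $L$ does not factor through a merge, then the arcs $\alpha(e)$ of all interior crossings can be chosen pairwise disjoint.
\end{lem}

\begin{proof}
Geodesic representatives minimize all intersections at once, so it suffices to treat each pair. The boxes of non-adjacent crossings become disjoint after a small displacement. So consider two adjacent interior crossings $e_j$ and $e_{j+1}$.

The arcs of $T_j$ and $T_{j+1}$ lie in the annulus inside $T_{j-1,j+2}$, and each joins the two rails. Call $u_{j-1}v_ju_{j+1}$ the first rail, and orient all arcs away from it. Their endpoints have the following $x$-coordinates.
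\[
\begin{array}{c|ccccc}
 &\gamma_j&\gamma_{j+1}&\gamma'_{j+1}&\alpha_j&\alpha_{j+1}\\ \hline
\text{first rail}&j-1&j+2&j&j&j+1\\
\text{second rail}&j+1&j&j+2&j&j+1
\end{array}
\]

Let $D$ be a middle leaf of $T_j$, extended to have boundary $K_j$. Apply Proposition~\ref{prop:two}(3) to $T_{j+1}$ and $D$, for either arc $a\in\{\gamma_{j+1},\gamma_{j+1}'\}$. Let $H$ be the half of the resulting disk whose boundary crosses the sector on the side $y\geq0$. As in Proposition~\ref{prop:criterion}, we have $0\leq D\cdot H\leq1$.

The surface $D$ and the northern cap of $K_j$ bound a $3$-chain, which meets $L$ in $\gamma_j$ and null-homotopic circles. The cap meets $T_{j+1}$ in the half-circle $\{x=j+1,\ y\leq0\}$. By Example~\ref{ex:box}, this half-circle has algebraic intersection zero with $\partial H$. Therefore $D\cdot H=\pm\gamma_j\cdot a$, and
\[
|\gamma_j\cdot\gamma_{j+1}|\leq1,\qquad|\gamma_j\cdot\gamma'_{j+1}|\leq1 .
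\]
We can slide $\gamma'_{j+1}$ to $\gamma_{j+1}$ across the disk inside $T_{j+1}$. Its ends pass an end of $\gamma_j$ exactly once, so the two intersection numbers differ by one. One of them is therefore zero, and in an annulus the corresponding arcs can then be made disjoint.

Suppose that $\gamma_j$ and $\gamma_{j+1}$ are disjoint. The boundary of the annulus runs from left to right along both rails. So these two arcs bound a rectangle together with the segment $[j-1,j+2]$ of the first rail and the segment $[j,j+1]$ of the second. The rectangle lies on the inner side of both arcs, so $\ell_j+\ell_{j+1}=0$. By Corollary~\ref{cor:merge}, applied to $T_{j+1}$ and $D$, the filling factors through a merge, contrary to assumption.

Hence $\gamma_j$ and $\gamma'_{j+1}$ are disjoint. By the table, we can slide them to $\alpha_j$ and $\alpha_{j+1}$ without changing the order of their ends on either rail.
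\end{proof}

\subsection{The junction of two blocks}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
Suppose that $L$ does not factor through a merge, and choose the arcs $\alpha(e)$ disjoint. Let $e_1,\dots,e_N$ be the first block with an interior crossing. Since $\La(m,0)\simeq\La(m)$, we may assume that another block $f_1,f_2,\dots$ follows it.

Draw the front on the cylinder of Example~\ref{ex:vertical}. We assume that the $e_j$ are crossings $\sigma_2$. The other case follows by applying the same argument to the image of $L$ under complex conjugation, which reflects the cylinder and exchanges $\sigma_1$ with $\sigma_2$. By \eqref{eq:R2}, the part of the link to the left of $e_2$ joins the strands as $(12)(34)$.

\textbf{A graph that carries the homology of $L$.} Let $E$ be the set of interior crossings other than $e_2$ and $f_2$. Put $G=\La\cup\bigcup_{e\in E}\alpha(e)$, and let $L'$ be the result of cutting $L$ along these arcs. By the orientation statement in Lemma~\ref{lem:pieces}, each cut changes the boundary by deleting the crossing from its block.

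If $f_2$ is interior, then $\partial L'$ has the pattern of the knot $\cU\sigma_2^2\sigma_1^2\cN$, and $\chi(L')=0$. If $f_2$ is not interior, then $\partial L'$ has the pattern of the knot $\cU\sigma_2\cU$, and $\chi(L')=1$. So $L'$ is a M\"obius band or a disk. In both cases $H_1(L,G;\Q)=H_1(L',\partial L';\Q)=0$. A class in $H^1(L;\Z)$ is therefore determined by its restriction to $G$.

For a piece $u$ of the front, let $[u]\in H^1(G)$ count the signed passages of a cycle through $u$ from left to right. The arc $\gamma_j$ is parallel to $\alpha_j$. After shrinking $T_j$ slightly, we can thus take it to meet $G$ only at its endpoints. Since it is co-oriented outward,
\begin{equation}\label{eq:ellj}
\ell_j=[u_j]-[u_{j-1}]\quad\text{on }G.
\end{equation}
The same formula holds in the next block. If $f_2$ is interior, write $\ell_f$ for the class of its box.

\textbf{A sphere with three rungs.} The strand that descends through $e_N$ goes on to descend through $f_1$. Apply the binding move to a short piece of it between these two crossings. The new backward strand starts at a right cusp just after $e_N$, crosses the other three strands, and ends at a left cusp just before $f_1$. Let $*$ be its crossing with strand $4$.

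The two blocks now use disjoint pairs of strands. By a planar isotopy, slide the new left cusp and the crossings $f_1$, $f_2$ and $*$ to the left, until $e_2$, $*$ and $f_2$ lie on one vertical circle. Both twist regions are carried along intact. The vertical sphere $S$ over this circle meets $\La$ in six points and has three rungs.

Let $r_e,r_*,r_f$ be the rising strands at these three crossings, and let $d_e,d_*,d_f$ be the descending strands. The descending strands contain the north points. To the left of $S$ the link consists of three arcs, joining $r_e$ to $d_f$, $r_*$ to $d_e$, and $r_f$ to $d_*$. No crossing of $E$ lies on that side. Hence
\begin{equation}\label{eq:left}
[r_e]=-[d_f],\qquad[r_*]=-[d_e],\qquad[r_f]=-[d_*].
\end{equation}
We also have $[d_e]=[u_1]$ and $[r_e]=[u_2]$. Moreover $[d_*]=-[u_{N-1}]$, because $u_{N-1}$ continues through $e_N$ and the new right cusp into the backward strand. With \eqref{eq:ellj} and \eqref{eq:left}, this gives
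\begin{equation}\label{eq:three}
[d_e]+[d_f]=-\ell_2,\qquad
[d_*]+[d_f]=-\ell_f,\qquad
[d_e]+[d_*]=-(\ell_2+\dots+\ell_{N-1}),
\end{equation}
where the middle identity applies when $f_2$ is interior.

Let $Q$ be the leaf of $S$ given by Proposition~\ref{prop:three}. After a small displacement, the boxes of the crossings in $E$ lie strictly to the right of $S$. The ball that fills $S$ is disjoint from the balls that fill them, so it misses a representative of each $\alpha(e)$ with $e\in E$.

By \eqref{eq:class}, the restriction of $\ell(Q)$ to $G$ is therefore the sum of the classes $[u]$ over the strands north of $Q$. The six classes sum to zero by \eqref{eq:left}. So in both cases of Proposition~\ref{prop:three}, $\ell(Q)$ is the sum of two of $[d_e],[d_*],[d_f]$.

Extend $Q$ to a divisor. At each of $e_2$ and $f_2$, arrange that its boundary crosses the rung along the vertical line $y=0$ if it crosses the rung at all, and stays away from the boxes otherwise. Then $\partial Q$ meets the boxes of $e_2$ and $f_2$ at most in their poles. After a small push to the left near the rung of $e_2$, it is also disjoint from $T_3,\dots,T_{N-1}$. There are three cases.

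\textbf{Case 1: $\ell(Q)=[d_e]+[d_f]$.} By \eqref{eq:three}, Corollary~\ref{cor:merge} applies to $e_2$ and $Q$.

\textbf{Case 2: $\ell(Q)=[d_*]+[d_f]$.} If $f_2$ is interior, Corollary~\ref{cor:merge} applies to $f_2$ and $Q$. Otherwise $L'$ is a disk. Its boundary is then a cycle in $G$ that is null-homologous in $L$ and runs once along every part of $\La$. On this cycle each of $[d_e],[d_*],[d_f]$ takes the value $\pm1$, and the first and third classes in \eqref{eq:three} vanish. So $\ell(Q)$ takes the value $\pm2$ on it, which is impossible.

\textbf{Case 3: $\ell(Q)=[d_e]+[d_*]$.} We construct divisors $D_2,\dots,D_{N-1}$ with
\[
\ell(D_j)=-(\ell_j+\dots+\ell_{N-1}),
\]
such that $\partial D_j$ meets $T_j$ at most in its poles and misses $T_i$ for $i>j$. Start with $D_2=Q$.

Given $D_j$ with $j<N-1$, choose auxiliary data that make it holomorphic, and take a middle leaf of $T_j$. This leaf has class $\ell_j$ and meets $D_j$ positively in at most one point. Its boundary is isotopic to $K_j$ through parallels of $T_j$ that avoid $\La$, and these also avoid $\partial D_j$. Push $K_j$ slightly to the left near the rung of $e_{j+1}$, so that it misses $T_{j+2}$. Extend the leaf to a divisor with this boundary, take its union with $D_j$, and smooth the node if there is one. The result is $D_{j+1}$.

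Corollary~\ref{cor:merge} now applies to $e_{N-1}$ and $D_{N-1}$.

In every case $L$ factors through a merge, a contradiction.
\end{proof}

\section{Counting the Fillings}

In this section we deduce the classification from Theorem~\ref{thm:merge}. The base case is the theorem of Eliashberg and Polterovich \cite{EP} that the max-tb unknot has a unique Lagrangian disk filling up to Hamiltonian isotopy. By Lemma~\ref{lem:euler}, all of its fillings are disks.

\begin{prop}\label{prop:count}
If $|m|\geq1$, then $|\Fill(\La(m))|\leq C_{m_1}\cdots C_{m_k}$.
\end{prop}

\begin{proof}
Let $L_0$ be the standard filling of the unlink $\La(0,\dots,0)$. Consider a sequence of merges that reduces each block to two crossings. Concatenating it with $L_0$ gives a filling of $\La(m)$. Every filling arises in this way: for $|m|=1$ this follows from uniqueness, and in general it follows by induction from Theorem~\ref{thm:merge}.

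The merges in block $i$ are recorded by an ordered pair of planar binary trees with $m_i+2$ leaves in total. Since disjoint merges commute, the filling depends only on these pairs of trees.

Write $A\wedge B$ for the tree whose root has the subtrees $A$ and $B$. We claim that replacing a pair $(A,B\wedge C)$ by $(A\wedge B,C)$ does not change the filling. Order the merges so that the one at the displayed root is attached directly to $L_0$. In both cases this produces a filling of the same max-tb unknot, so the two results are Hamiltonian isotopic. The remaining merges are the same in the two cases, which proves the claim.

By repeating this move, we may assume that the second tree of each pair is a single leaf. The first tree then has $m_i+1$ leaves, and there are $C_{m_i}$ such trees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:seeds}]
By \eqref{eq:dictionary} and Proposition~\ref{prop:count}, the link $\La[n_1,\dots,n_k]$ has at most $C_{n_1-1}C_{n_2-2}\cdots C_{n_{k-1}-2}C_{n_k-1}$ fillings. By \cite[Theorem 1.2]{CHW}, admissible pinching sequences give at least this many Hamiltonian isotopy classes, all in one smooth isotopy class. So they give every filling, and the bound is attained.

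By \cite[Theorem 1.1 and Proposition 5.11]{CHW}, each of these classes induces a well-defined cluster chart, and every cluster chart occurs. The number of seeds is the same product of Catalan numbers, so the map from fillings to seeds is a bijection.
\end{proof}

\end{document}
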